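\documentclass[12pt, leqno]{article}
\usepackage{fullpage}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{Q}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\acc}{\operatorname{acc}}
\newcommand{\rf}{\operatorname{ref}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\GP}{\Game\mathbf{\Pi}^0_3}
\newcommand{\GS}{\Game\mathbf{\Sigma}^0_3}
\newcommand{\res}{{\upharpoonright}}

\title{The Complexity of Antidifferentiation\\ in Several Variables}
\author{Claude}
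\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
On the line, Denjoy's totalization recovers the primitive of any derivative by a transfinite process, and in consequence the derivatives form a coanalytic set. It is shown here that both facts fail in several variables. For $n\geq 2$, the set of continuous functions on $\R^n$ which are the divergence of an everywhere differentiable vector field is complete for the class $\GP$. That is, deciding whether $\dv v=f$ has a differentiable solution is exactly as hard as deciding who wins an infinite game with an $F_{\sigma\delta}$ payoff. In particular this set is $\mathbf{\Delta}^1_2$ but neither analytic nor coanalytic. The same classification holds for exact $k$-forms whenever $2\leq k\leq n$, with or without continuity. Further, there is a computable function which is the divergence of an everywhere differentiable Lipschitz field, but of no differentiable field which is hyperarithmetic, or even computable by an infinite time Turing machine. The upper bounds come from a necessary and sufficient condition for an arbitrary form to have a primitive.
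\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}\label{sec:intro}

The problem of the primitive has two parts: to decide whether a given function is a derivative, and if it is, to find a function of which it is the derivative. On an interval, both parts are solved by Denjoy's totalization, which reaches the primitive through a countable transfinite sequence of Lebesgue integrations and passages to the limit (cf.\ \cite{Sak37} Chapter VIII). This paper determines the logical complexity of the same problem in several variables, where its simplest instance is the equation $\dv v=f$.

Let us first recall what is known in one variable. A derivative is a pointwise limit of continuous functions, and so it can be coded by a point of the Polish space $(C[a,b])^{\omega}$. Totalization shows that the primitive, normalized to vanish at $a$, is hyperarithmetic in any such code. Hence the existential quantifier in ``there is a primitive'' adds no complexity, and the set of codes of derivatives is coanalytic. This observation goes back to Ajtai. Dougherty and Kechris (\cite{DK91}, \cite{Kec87}) proved that it is optimal: there is no Borel way to recognize derivatives among the convergent sequences, and no Borel way to integrate them. Walsh \cite{Wal17} extended the analysis to the whole Denjoy integral and showed that its graph is coanalytic and not Borel. He asked whether the set of Denjoy integrable functions, which is $\mathbf{\Sigma}^1_2$ on its face, fails to be coanalytic, and if so whether it fails to be $\mathbf{\Delta}^1_2$. Westrick \cite{Wes20} showed that it is complete coanalytic. Thus on the line these problems all stop at the first level of the projective hierarchy.

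In several variables the problem of the primitive is naturally stated for differential forms. By a $k$-form we mean an arbitrary function from $\R^n$ to the finite-dimensional space $\Lambda^k$ of alternating $k$-linear forms on $\R^n$. Differentiability is always meant in the usual Fr\'echet sense. If a form $v$ is differentiable at $x$, then $dv(x)$ is computed from its partial derivatives at $x$ by the usual formula.

\begin{defn}\label{defn:primitive}
Let $1\leq k\leq n$. A {\it primitive} of a $k$-form $f$ on $\R^n$ is an everywhere differentiable $(k-1)$-form $v$ such that $dv(x)=f(x)$ for all $x\in\R^n$.
\end{defn}

\noindent When $k=1$, the primitive is unique up to a constant and can be found by totalizing along segments. When $k\geq 2$, it is far from unique. The case $k=2$, $n=3$ is the problem of finding a vector potential, and the case $k=n$ is the divergence equation. For the latter we use the language of functions and vector fields, and we set
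\begin{equation}
\Div_n=\{f\in C(\R^n): f=\dv v \mbox{ for some everywhere differentiable } v:\R^n\rightarrow\R^n\}
\end{equation}
Spaces of continuous functions are given the Polish topology of locally uniform convergence.

Of course $\Div_1=C(\R)$. For $n\geq 2$, the non-absolute integrals of Mawhin \cite{Maw81} and Pfeffer \cite{Pfe86} integrate the divergence of any differentiable field. But what they recover is the flux of the field through the boundaries of cubes, and they do not produce a field. It is also known that the equation is delicate for continuous data. By the work of Preiss \cite{Pre97} and McMullen \cite{McM98}, a bounded or even a continuous function need not be the divergence of a Lipschitz field (see also \cite{BB03}). This is the dual form of Ornstein's non-inequality \cite{Orn62}. These results show that an obstruction exists, and leave open how hard it is to tell whether a given function has a primitive. The definition shows only that $\Div_n$ is $\mathbf{\Sigma}^1_2$.

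The answer involves the game quantifier (cf.\ \cite{Mos09} \S6D). Recall that the $\mathbf{\Pi}^0_3$ sets are the $F_{\sigma\delta}$ sets, and the $\mathbf{\Sigma}^0_3$ sets are their complements.

\begin{defn}\label{defn:gq}
Let $X$ be a Polish space and let $P\subseteq X\times\omega^{\omega}$. For $z\in X$, consider the game in which players I and II alternately choose the entries of a sequence $y\in\omega^\omega$, and I wins iff $(z,y)\in P$. Then $\Game P$ is the set of $z$ for which I has a winning strategy. The class $\GP$ consists of the sets $\Game P$ with $P$ in $\mathbf{\Pi}^0_3$, and similarly for other boldface and lightface classes. A set is {\it $\GP$-complete} if it is in $\GP$ and every $\GP$ subset of $\omega^\omega$ is a continuous preimage of it.
\end{defn}

\noindent These games are determined, by a theorem of Davis \cite{Dav64}. Hence the $\GS$ sets are the complements of the $\GP$ sets, and both classes are contained in $\mathbf{\Delta}^1_2$. As they have universal sets, they are distinct. They are also very large. Open and closed games already give the coanalytic and analytic sets, and Burgess \cite{Bur83} showed that Kolmogorov's $R$-sets are the $\Game\mathbf{\Delta}^0_3$ sets. The $R$-sets include everything that can be built from open sets by complementation and the Suslin operation. Our main result is the following.

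\begin{thm}\label{thm:main}
For every $n\geq 2$, the set $\Div_n$ is $\GP$-complete. In particular it is $\mathbf{\Delta}^1_2$, but it is not analytic, not coanalytic, and not an $R$-set.
\end{thm}

\noindent The familiar non-Borel sets of analysis are complete for the first or second level of the projective hierarchy (cf.\ \cite{Bec92} and \cite{Kec95} \S\S27, 33, 37). The set of divergences lies strictly between the two.

The effective form of this theorem says that there is no analogue of totalization for the divergence equation. Let $\mathcal{D}$ be the class of sets of natural numbers which are both $\Game\Sigma^0_3$ and $\Game\Pi^0_3$ in the lightface sense. It contains the hyperarithmetic sets and Kleene's $\mathcal{O}$. By a theorem of Welch \cite{Wel15}, it also contains every set decidable by an infinite time Turing machine. (For the logical strength of these games, see also \cite{Wel11} and \cite{Hac15}.) Let the {\it code} of a continuous field $v$ be the set of triples $(i,q,r)$ with $q\in\mathbb{Q}^n$, $r\in\mathbb{Q}$ and $v_i(q)<r$.

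\begin{thm}\label{thm:effective}
For every $n\geq 2$ there is a computable $f\in C(\R^n)$, supported in the unit cube, such that (i) $f$ is the divergence of a compactly supported, Lipschitz, everywhere differentiable field, and (ii) no everywhere differentiable field with divergence $f$ has its code in $\mathcal{D}$.
\end{thm}

The classification is not changed by passing to other degrees or by dropping continuity. Let $\Delta_{n,k}$ be the set of continuous $k$-forms on $\R^n$ which have a primitive. Following the coding of Dougherty and Kechris, let $\overline{\Delta}_{n,k}$ be the set of sequences of continuous $k$-forms which converge pointwise to a form with a primitive.

\begin{thm}\label{thm:forms}
Let $2\leq k\leq n$. Then $\Delta_{n,k}\subseteq C(\R^n,\Lambda^k)$ and $\overline{\Delta}_{n,k}\subseteq (C(\R^n,\Lambda^k))^{\omega}$ are both $\GP$-complete.
\end{thm}

The upper bounds rest on a characterization of the forms which have a primitive. It is phrased in terms of a game in which one player gradually specifies a form while the other gradually specifies a point. Here and below, $\|\cdot\|$ is the maximum norm on $\R^n$ and $|\cdot|$ is the Euclidean norm.

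\begin{defn}\label{defn:pgame}
Let $f$ be a $k$-form on $\R^n$. In round $m=0,1,2,\ldots$ of the {\it primitive game} $\mathcal{G}(f)$, player I chooses a $(k-1)$-form $u_m$ whose coefficients are polynomials over $\mathbb{Q}$, and then player II chooses a point $x_m\in 2^{-m}\Z^n$. For $m\geq 1$, player I must obey the rule
\begin{equation}\label{eqn:rule}
|u_m-u_{m-1}|\leq 8^{-m} \mbox{ on } [-m,m]^n
\end{equation}
so that his moves converge to a continuous form $u$. The moves of II {\it settle on} a point $x$ if $\|x_m-x\|\leq 2^{-m}$ for all sufficiently large $m$. Player I wins if they settle on no point, or if they settle on a point $x$ at which $u$ is differentiable and $du(x)=f(x)$.
\end{defn}

\begin{thm}\label{thm:game}
Let $2\leq k\leq n$ and let $f$ be any $k$-form on $\R^n$. Then $f$ has a primitive if and only if player I has a winning strategy in $\mathcal{G}(f)$.
\end{thm}

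\noindent A winning strategy provides a different form for each way of approaching each point, and each of these forms need only be differentiable at that one point. The content of the theorem is that they can be merged. We average them over a random approach to the point. This succeeds on a portion of any given closed set, and an exhaustion argument in the manner of Denjoy does the rest.

The idea behind the lower bound is as follows. Given a solution $v$ of $\dv v=f$, consider the mean value of $\partial_1v_1$ along a shrinking sequence of cubes. By letting $f$ oscillate slightly across thin layers, alternately horizontal and vertical, one can force this mean value to drift upwards along some such sequence. This is the mechanism of the counterexamples of Ornstein and Preiss, and of those of Burago and Kleiner \cite{BK98} and McMullen for the Jacobian. The new ingredient is a supply of opportunities to cancel the drift in advance. On a small isolated cube, the mean value can be changed at will by adding a divergence-free field. But the change can be seen from the neighboring cubes, and so differentiability requires the changes to tend to zero along every sequence of cubes, whether it enters the isolated cubes or only passes by them. A solution thus behaves like a bidder whose accepted bids must cover a debt, and whose bids, accepted or not, must tend to zero. We show that this bidding problem can simulate every $\mathbf{\Pi}^0_3$ game.

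The paper is organized as follows. In \S\ref{sec:basic} we prove some lemmas on continuous closed forms. In \S\ref{sec:game} we prove Theorem~\ref{thm:game} and deduce the upper bounds. In \S\ref{sec:bidding} we reduce $\mathbf{\Pi}^0_3$ games to the bidding game, and in \S\ref{sec:cubes} we associate a continuous function to each such game. In \S\ref{sec:calibrate} it is shown that the function is a divergence exactly when the first player wins, and Theorems~\ref{thm:main}, \ref{thm:effective} and~\ref{thm:forms} are deduced at the end of that section. Some open problems are collected in \S\ref{sec:questions}.

\section{Basic Lemmas on Closed Forms}\label{sec:basic}

From now on $2\leq k\leq n$. Cubes, of any dimension, are closed and have their edges parallel to the axes, and $|R|$ is the volume of the cube $R$ in its own dimension. Balls are open, and $tB$ is the ball concentric with $B$ and $t$ times as large. The letter $C$ denotes constants which may change from line to line. A continuous form is {\it weakly closed} if its exterior derivative in the sense of distributions is zero. Locally uniform limits of weakly closed forms are weakly closed. We begin with four standard facts.

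\begin{lem}\label{lem:standard}
Let $u$ be a continuous $(k-1)$-form.
\begin{enumerate}
\item[(i)] Suppose that $u$ is differentiable at $x$, and that $R_0\supseteq R_1\supseteq\cdots$ are $k$-dimensional cubes shrinking to $x$. Then $|R_j|^{-1}\int_{\partial R_j}u$ tends to the coefficient of $du(x)$ corresponding to the plane of these cubes.
\item[(ii)] If $u$ is defined on $\R^n$ and $\int_{\partial R}u=0$ for all $k$-dimensional cubes $R$, then $u$ is weakly closed.
\item[(iii)] If $u$ is weakly closed near $x$ and differentiable at $x$, then $du(x)=0$.
\item[(iv)] If $v$ is an everywhere differentiable vector field and $\dv v$ is continuous, then the flux of $v$ out of any $n$-dimensional cube $R$ is $\int_R\dv v$.
\end{enumerate}
\end{lem}
\begin{proof}
For (i), apply Stokes' theorem to the affine approximation of $u$ at $x$. On a cube of side $\rho$, the remainder contributes $o(\rho)\cdot\rho^{k-1}$ to the integral. For (ii), the mollifications of $u$ satisfy the same hypothesis, and so they are closed by (i). For (iii), the weakly closed forms $y\mapsto (u(x+ry)-u(x))/r$ converge locally uniformly to $y\mapsto Du(x)y$ as $r\rightarrow 0$. Part (iv) is Goursat's bisection argument. If the flux and the integral differed by $\gamma|R|>0$, then there would be nested cubes $R_j$, each half the size of the last, on which they differed by at least $\gamma|R_j|$. This contradicts (i).
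\end{proof}

Say that a form $g$ is {\it H\"older at} $x$ if $|g(y)-g(x)|=O(|y-x|^{\alpha})$ as $y\rightarrow x$, for some $\alpha>0$. The next lemma is a version of the classical pointwise estimate for the Newtonian potential (cf.\ \cite{CZ61}).

\begin{lem}\label{lem:potential} (Potential Lemma)
Let $B$ be a ball, let $1\leq j\leq n$, and let $g$ be a bounded, continuous, weakly closed $j$-form on $2B$. Then there is a continuous $(j-1)$-form $\psi$ on $B$ such that (i) $d\psi=g$ in the sense of distributions, (ii) $\sup_B|\psi|\leq C\sup_{2B}|g|$ with $C$ depending only on $B$, and (iii) $\psi$ is differentiable at every point of $B$ at which $g$ is H\"older.
\end{lem}
\begin{proof}
Let $\chi$ be smooth, compactly supported in $2B$, and equal to $1$ on $\frac32B$. The operator $dd^{\ast}+d^{\ast}d$ acts on each coefficient as minus the Laplacian. Let $N$ be its fundamental solution, and put
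\[
\psi_1=d^{\ast}(N\ast(\chi g)), \hspace{8mm} g_1=d^{\ast}(N\ast(d\chi\wedge g))
\]
Since $d(\chi g)=d\chi\wedge g$, we have $\chi g=d\psi_1+g_1$. As $\nabla N$ is locally integrable, both $\psi_1$ and $g_1$ are continuous, and bounded on $B$ by $C\sup|g|$. On $\frac32B$ the form $g_1$ is smooth, because $d\chi$ vanishes there, and closed, because it equals $g-d\psi_1$. The radial homotopy formula gives a smooth $\psi_2$ on $B$ with $d\psi_2=g_1$ and $\sup_B|\psi_2|\leq C\sup_B|g_1|$. Then $\psi=\psi_1+\psi_2$ satisfies (i) and (ii).

For (iii), suppose that $g$ is H\"older at $x$ with exponent $\alpha$. We may assume that $x=0$ and $\alpha<1$. The contribution of $\chi\cdot g(0)$ to $\psi_1$ is smooth. So it suffices to show that $H\ast\gamma$ is differentiable at $0$ when $H=\partial_iN$ and $\gamma$ is continuous and compactly supported with $|\gamma(y)|\leq C|y|^{\alpha}$. We have $|D^lH(y)|\leq C|y|^{1-n-l}$ for $l=0,1,2$. In particular $\int\nabla H(-y)\gamma(y)\,dy$ converges absolutely. Now consider
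\[
\int\bigl(H(z-y)-H(-y)-z\cdot\nabla H(-y)\bigr)\gamma(y)\,dy
\]
On $|y|>2|z|$ the integrand is at most $C|z|^2|y|^{\alpha-n-1}$, which contributes $O(|z|^{1+\alpha})$. On $|y|\leq 2|z|$ each of the three terms separately contributes $O(|z|^{1+\alpha})$. Hence $H\ast\gamma$ is differentiable at $0$.
\end{proof}

For the rest of this section fix a continuous $(k-1)$-form $u_{\ast}$ on $\R^n$. A {\it variant} of $u_\ast$ on an open set $U$ is a continuous form $v$ on $U$ such that $v-u_{\ast}$ is weakly closed. Let $\Omega$ be the union of the open sets on which $u_\ast$ has an everywhere differentiable variant.

\begin{lem}\label{lem:gluing} (Gluing Lemma)
Let $v$ be a variant of $u_\ast$ on $U$. Then there is a variant $v'$ on $U$ which is differentiable at every point of $U\cap\Omega$, and at every point of $U\setminus\Omega$ at which $v$ is differentiable.
\end{lem}
\begin{proof}
We may assume that $U\cap\Omega$ is non-empty. Cover it by balls $B_1,B_2,\ldots$ such that the balls $5B_i$ are contained in $U\cap\Omega$, form a locally finite family in that set, and carry differentiable variants $z_i$. Put
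\[
\delta_i=2^{-i}\min\{1,\dist(2B_i,\R^n\setminus\Omega)\}^2>0
\]
where the distance to the empty set is infinite. We define variants $v_0=v,v_1,v_2,\ldots$ on $U$.

Given $v_{i-1}$, the form $g_i=z_i-v_{i-1}$ is continuous and weakly closed on $5B_i$. Its mollifications are smooth and closed on $4B_i$ and converge to it uniformly there. By restricting $z_i$ to $4B_i$ and subtracting one of them from it, we can make $\sup_{4B_i}|g_i|$ as small as we please. Since $k-1\geq 1$, the Potential Lemma applies to $g_i$ and gives a form $\psi_i$ on $2B_i$. Let $\chi_i$ be smooth, compactly supported in $2B_i$, and equal to $1$ on $B_i$. Set
\[
v_i=v_{i-1}+d(\chi_i\psi_i)=v_{i-1}+\chi_ig_i+d\chi_i\wedge\psi_i
\]
This is a variant on $U$, and if $g_i$ was made small enough then $|v_i-v_{i-1}|\leq\delta_i$. It agrees with $z_i$ on $B_i$, and so is differentiable there. It is also differentiable wherever $v_{i-1}$ is. For, if $v_{i-1}$ is differentiable at $x\in 2B_i$, then so is $g_i$, and then so is $\psi_i$ by the Potential Lemma.

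The uniform limit $v'$ of the $v_i$ is a variant on $U$. Near any point of $U\cap\Omega$ the sequence $v_i$ is eventually constant, and so $v'$ is differentiable there. If $x\in U\setminus\Omega$, then the choice of $\delta_i$ gives $|v'(y)-v(y)|\leq|y-x|^2$ for all $y\in U$. So $v'$ is differentiable at $x$ if $v$ is.
\end{proof}

\begin{cor}\label{cor:portion}
Suppose that for every non-empty closed $K\subseteq\R^n$ there is a ball $B$ meeting $K$ and a variant of $u_\ast$ on $B$ which is differentiable at each point of $K\cap B$. Then $u_\ast$ has an everywhere differentiable variant on $\R^n$.
\end{cor}
\begin{proof}
If $K=\R^n\setminus\Omega$ were non-empty, then the hypothesis and the Gluing Lemma would give a differentiable variant on a ball meeting $K$, contrary to the definition of $\Omega$. So $\Omega=\R^n$, and we may apply the Gluing Lemma to $u_\ast$ itself.
\end{proof}

\section{The Primitive Game}\label{sec:game}

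In this section we prove Theorem~\ref{thm:game}. For the next two propositions, fix a $k$-form $f$ and a winning strategy for I in $\mathcal{G}(f)$. If $t=(t_0,\ldots,t_{m-1})$ is a finite sequence of moves of II, let $u_t$ be the move which the strategy then makes in round $m$. If $\pi=(\pi_0,\pi_1,\ldots)$ is an infinite sequence of moves of II, let $u_{\pi}=\lim_m u_{\pi\res m}$. By (\ref{eqn:rule}),
\begin{equation}\label{eqn:close}
|u_{\pi}-u_{\pi\res m}|\leq 8^{-m} \mbox{ on } [-m,m]^n
\end{equation}
The first step is to see that all of these forms have the same distributional derivative.

\begin{prop}\label{prop:same}
For any $\pi$ and $\sigma$, the form $u_{\pi}-u_{\sigma}$ is weakly closed.
\end{prop}
\begin{proof}
For a $k$-dimensional cube $R$, write $\Phi(R,\pi,\sigma)=|R|^{-1}\,|\int_{\partial R}(u_{\pi}-u_{\sigma})|$. By Lemma~\ref{lem:standard}~(ii), it suffices to derive a contradiction from $\Phi(R,\pi,\sigma)=2\gamma>0$. Note that if a cube is divided into congruent subcubes, then $\Phi$ is at least as large on one of them as on the whole.

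Let $m$ be large, and in particular let $R\subseteq[-m,m]^n$. For $j\geq m$ we define nested cubes $R_j\subseteq R$, with side in $(2^{-j-2},2^{-j-1}]$, and sequences $\pi^j,\sigma^j$. Let $\pi^m=\pi$ and $\sigma^m=\sigma$, and by repeated bisection choose $R_m$ with $\Phi(R_m,\pi,\sigma)\geq 2\gamma$. Given $R_j$, choose $y_j\in 2^{-j}\Z^n$ such that $\|y-y_j\|\leq 2^{-j}$ for all $y\in R_j$. Let $\pi^{j+1}$ and $\sigma^{j+1}$ result from $\pi^j$ and $\sigma^j$ by changing the entry of index $j$ to $y_j$. By (\ref{eqn:close}) this changes each of the two forms by at most $2\cdot 8^{-j}$ on $R$, and so it changes the value of $\Phi$ on $R_j$ by at most $C4^{-j}$. Hence bisecting $R_j$ gives a cube $R_{j+1}$ with
\[
\Phi(R_{j+1},\pi^{j+1},\sigma^{j+1})\geq\Phi(R_j,\pi^j,\sigma^j)-C4^{-j}
\]
Let $\pi^{\infty}$ and $\sigma^{\infty}$ be the limiting sequences. They have the same first $j$ entries as $\pi^j$ and $\sigma^j$. So by (\ref{eqn:close}) again, $\Phi(R_j,\pi^{\infty},\sigma^{\infty})\geq 2\gamma-C4^{-m}\geq\gamma$ for all $j\geq m$, provided that $m$ was large enough. But both sequences settle on the point $x$ common to the $R_j$. As the strategy is winning, $u_{\pi^\infty}-u_{\sigma^\infty}$ is differentiable at $x$, with exterior derivative $f(x)-f(x)=0$. This contradicts Lemma~\ref{lem:standard}~(i).
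\end{proof}

Let $u_\ast$ be any one of the forms $u_\pi$, so that all the others are variants of it. We now verify the hypothesis of Corollary~\ref{cor:portion}.

\begin{prop}\label{prop:average}
For every non-empty closed $K\subseteq\R^n$ there is a ball $B$ meeting $K$ and a variant of $u_\ast$ on $B$ which is differentiable at each point of $K\cap B$.
\end{prop}
\begin{proof}
We begin by finding a uniform bound. Let $X$ be the set of pairs $(x,\pi)$ such that $x\in K$ and $\|\pi_m-x\|<2^{-m}$ for all $m$. This is a non-empty $G_{\delta}$ subset of $K\times\prod_m2^{-m}\Z^n$, and hence a Polish space. Let $X_L$ consist of those $(x,\pi)\in X$ such that
\begin{equation}\label{eqn:lip}
|u_{\pi}(x+z)-u_{\pi}(x)|\leq L|z| \mbox{ whenever } |z|\leq 1
\end{equation}
The sets $X_1,X_2,\ldots$ are closed in $X$ by (\ref{eqn:close}), and they cover $X$ because the strategy is winning. By the Baire Category Theorem, some $X_L$ has an interior point $(x^0,\pi^0)$. So there is a ball $B_0$ centered at $x^0$ and an initial segment $s=\pi^0\res M$ such that (\ref{eqn:lip}) holds for all $(x,\pi)\in X$ with $x\in B_0$ and $\pi\supseteq s$. By increasing $M$ and then shrinking $B_0$, we may assume that $B_0\subseteq[-M,M]^n$, that $B_0$ has diameter at most $1$, and that $\|s_m-x\|<2^{-m}$ for all $x\in B_0$ and $m<M$.

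Next we form the average. Fix a smooth $\varphi\geq 0$, compactly supported in $(-1,1)^n$, whose integer translates sum to $1$. For $J\geq M$, let $T_J$ be the set of sequences of $J$ moves of II which extend $s$. For $t\in T_J$ and $x,y\in B_0$, put
\[
w_t(x)=\prod_{M\leq m<J}\varphi(2^m(x-t_m)), \hspace{8mm} F_J(x,y)=\sum_{t\in T_J}w_t(x)\,u_t(y)
\]
Only finitely many terms of the sum are non-zero. We have $\sum_{t\in T_J}w_t=1$. By the product rule, since each undifferentiated factor sums to $1$, we also have
\begin{equation}\label{eqn:weights}
\sum_{t\in T_J}|D^lw_t(x)|\leq C2^{lJ} \hspace{8mm} (l=0,1,2)
\end{equation}
Now $F_{J+1}(x,y)-F_J(x,y)=\sum_{t\in T_{J+1}}w_t(x)(u_t-u_{t\res J})(y)$. So (\ref{eqn:rule}) and (\ref{eqn:weights}) show that the derivatives of order $l\leq 2$ of this difference in the first variable are at most $C2^{lJ}8^{-J}$. Hence $F_J$ converges uniformly to a function $F$. Writing $\partial$ for the derivative in the first variable, it follows also that $\partial F$ is jointly continuous, that it is Lipschitz in the first variable uniformly in the second, and that
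\begin{equation}\label{eqn:tail}
|\partial F-\partial F_J|\leq C4^{-J}
\end{equation}
Moreover $F(x,y)=\int u_{\pi}(y)\,d\mu_x(\pi)$, where $\mu_x$ is the product measure on sequences extending $s$ which gives the initial segment $t$ the probability $w_t(x)$. Define $v(x)=F(x,x)$.

We claim that $v$ is differentiable at each $x\in K\cap B_0$. For $\mu_x$-almost every $\pi$ we have $(x,\pi)\in X$, so that $u_\pi$ is differentiable at $x$ and satisfies (\ref{eqn:lip}). By dominated convergence, $y\mapsto F(x,y)$ is differentiable at $x$. And by the continuity of $\partial F$,
\[
v(y)-F(x,y)=\partial F(x,x)(y-x)+o(|y-x|)
\]
This proves the claim.

The form $v$ need not be a variant of $u_\ast$, and it remains to correct it. For each finite $t$ choose an infinite sequence $\pi(t)\supseteq t$. By (\ref{eqn:close}), the form $v-u_\ast$ is the uniform limit of the forms $\sum_{t\in T_J}w_t\cdot(u_{\pi(t)}-u_\ast)$. By Proposition~\ref{prop:same} and the identity $\sum_tdw_t=0$, these have distributional derivatives $\sum_{t\in T_J}dw_t\wedge u_{\pi(t)}$. The latter differ from $\sum_{t\in T_J}dw_t\wedge u_t$ by at most $C4^{-J}$. Passing to the limit, in the sense of distributions we have
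\[
d(v-u_\ast)=g, \hspace{5mm}\mbox{where}\hspace{5mm} g(x)=\sum_{i=1}^ndx_i\wedge(\partial_iF)(x,x)
\]
So $g$ is bounded, continuous, and weakly closed.

Finally, we show that $g$ is H\"older at each $x\in K\cap B_0$. If $t\in T_J$ and $Dw_t(x)\neq 0$, then $\|t_m-x\|<2^{-m}$ for all $m<J$, and so $t$ extends to a sequence $\pi$ with $(x,\pi)\in X$. By (\ref{eqn:close}) and (\ref{eqn:lip}) we then have $|u_t(y)-u_t(x)|\leq L|y-x|+2\cdot 8^{-J}$ for $y\in B_0$. With (\ref{eqn:weights}) and (\ref{eqn:tail}), this gives
\[
|\partial F(x,y)-\partial F(x,x)|\leq C\bigl(2^JL|y-x|+4^{-J}\bigr) \hspace{8mm} (J\geq M)
\]
Taking $8^{-J}$ comparable to $|y-x|$, we see that the left-hand side is $O(|y-x|^{2/3})$. Since also $|\partial F(y,y)-\partial F(x,y)|\leq C|y-x|$, the form $g$ is H\"older at $x$. Now let $B=\frac12B_0$, and let $\psi$ be obtained from $g$ by the Potential Lemma. Then $v-\psi$ is a variant of $u_\ast$ on $B$ which is differentiable at each point of $K\cap B$.
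\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:game}]
If $v$ is a primitive of $f$, then I wins by ignoring his opponent and choosing $u_m$ within $8^{-m-2}$ of $v$ on $[-m-1,m+1]^n$. Conversely, suppose that I has a winning strategy. By Proposition~\ref{prop:average} and Corollary~\ref{cor:portion}, there is an everywhere differentiable variant $v$ of $u_\ast$ on $\R^n$. Given $x$, choose $\pi$ which settles on $x$. Then $v-u_\pi$ is weakly closed by Proposition~\ref{prop:same}, and it is differentiable at $x$. By Lemma~\ref{lem:standard}~(iii), $dv(x)=du_\pi(x)=f(x)$.
\end{proof}

\begin{cor}\label{cor:upper}
The sets $\overline{\Delta}_{n,k}$ and $\Delta_{n,k}$ are in $\GP$.
\end{cor}
\begin{proof}
Given a sequence $\bar f=(f_j)$ of continuous $k$-forms, modify the primitive game by replacing the condition $du(x)=f(x)$ with the condition that $f_j(x)$ converge to $du(x)$. If I has a winning strategy then $\bar f$ converges everywhere, since II can settle on any point. So by Theorem~\ref{thm:game}, he has one iff $\bar f\in\overline{\Delta}_{n,k}$. The moves range over countable sets, and so it suffices to check that the payoff is $\mathbf{\Pi}^0_3$ jointly in $\bar f$ and the play.

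A linear map $A:\R^n\rightarrow\Lambda^{k-1}$ is a form with constant exterior derivative $dA$. Now $u$ is differentiable at $x$ with $f_j(x)\rightarrow du(x)$ iff for every rational $\epsilon>0$ there are a rational $A$, a rational $\delta>0$ and a $J$ such that
\[
\forall\,|z|\leq\delta\;\;|u(x+z)-u(x)-Az|\leq\epsilon|z| \hspace{5mm}\&\hspace{5mm} \forall\,j\geq J\;\;|f_j(x)-dA|\leq\epsilon
\]
The displayed condition is closed, and so this defines a $\mathbf{\Pi}^0_3$ set $Y$ of triples $(\bar f,u,x)$. The plays obeying (\ref{eqn:rule}) form a closed set. Among them, let $Z_M$ consist of those for which there is an $x$ with $\|x_m-x\|\leq 2^{-m}$ for all $m\geq M$. By compactness $Z_M$ is closed, and $(u,x)$ is a continuous function on it. Player I wins iff he obeys (\ref{eqn:rule}) and, for every $M$, either the play is not in $Z_M$, or it is in $Z_M$ and $(\bar f,u,x)\in Y$. This is a $\mathbf{\Pi}^0_3$ condition. Finally, $\Delta_{n,k}$ is the preimage of $\overline{\Delta}_{n,k}$ under the continuous map $f\mapsto(f,f,\ldots)$.
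\end{proof}

\section{Colorings and the Bidding Game}\label{sec:bidding}

We turn now to the lower bound, and in this section we treat its combinatorial part. A {\it position} is a finite sequence of pairs of bits, and a {\it coloring} is a function $c$ from positions to positive integers. The colorings carry the product topology. In each round of the game $G(c)$, player I plays a bit and then player II plays a bit. Player I wins iff the colors of the successive positions tend to infinity. The following normal form is a routine variation on the fact that convergence to infinity is $\mathbf{\Pi}^0_3$-complete (cf.\ \cite{Kec95} \S23.A).

\begin{lem}\label{lem:normal}
For every $\GP$ set $A\subseteq\omega^\omega$ there is a continuous map $z\mapsto c_z$ such that $z\in A$ iff I has a winning strategy in $G(c_z)$. If $A$ is a lightface $\Game\Pi^0_3$ subset of $\omega$, then there is a computable such map.
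\end{lem}
\begin{proof}
Let $A=\Game P$. There is a clopen (respectively, computable) relation $R$ such that $(z,y)\in P$ iff for each $j$ there are only finitely many $m$ with $R(z,j,y\res m)$. For a finite sequence $s$ of length $|s|$, put
\[
e_z(s)=1+\min\bigl(\{j<|s|:R(z,j,s)\}\cup\{|s|\}\bigr)
\]
Then $(z,y)\in P$ iff $e_z(y\res m)\rightarrow\infty$.

Simulate the game on $\omega$ with bits as follows. The player whose turn it is signals the number $a$ by playing $0$ for $a$ rounds and then playing $1$. Meanwhile the bits of the other player are ignored. So each position $p$ determines a finite sequence $s$ of completed moves. If the last round of $p$ completes a move, let $c_z(p)=e_z(s)$. Otherwise let $c_z(p)=1+|s|$ if I is to move at $s$, and $c_z(p)=1+|p|$ if II is. A player who never completes a move then loses $G(c_z)$, and if all moves are completed then the two games have the same winner. So a winning strategy for either player in the original game yields one for the same player in $G(c_z)$, and the lemma follows by determinacy.
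\end{proof}

Fix a coloring $c$. We now describe a game in which all the options of player I are explored at once, so that his only choices are numerical.

\begin{defn}\label{defn:state}
A {\it state} is a finite set $S$ of pairs $(p,\kappa)$, where the $p$ are pairwise incomparable positions and each $\kappa$ is a rational in $[0,1)$. The {\it initial state} is $S_0=\{(\emptyset,0)\}$. If $S$ is non-empty, its {\it level} $j$ is the greatest color of its positions, and the pairs whose position has color $j$ are {\it active}. A {\it reply} for $S$ is a function $\theta$ which assigns a bit $\theta(p,i)$ to each active $p$ and each bit $i$. We define two operations, both of which leave the inactive pairs unchanged.
\begin{enumerate}
\item[(i)] $\acc(S)$ results from replacing each active $(p,\kappa)$ by $(p,\kappa+1/j)$, or deleting it if $\kappa+1/j\geq 1$.
\item[(ii)] $\rf(S,\theta)$ results from replacing each active $(p,\kappa)$ by the two pairs $(p^{\frown}(i,\theta(p,i)),\kappa)$ for $i=0,1$.
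\end{enumerate}
\end{defn}

\begin{defn}\label{defn:bidding}
The {\it bidding game} starts at $S_0$. At a non-empty state $S$, player II announces a reply $\theta$, then I names a real number $r$, called his {\it bid}, and then II either {\it accepts} or {\it refuses} the bid. The next state is $\acc(S)$ if she accepts and $\rf(S,\theta)$ if she refuses. A run {\it terminates} if it reaches the empty state.
\end{defn}

\noindent Note that $\rf(S,\theta)$ is never empty, and that from any state finitely many consecutive acceptances lead to the empty state. The next two propositions describe what each player can achieve.

\begin{prop}\label{prop:bidI}
Suppose that I has a winning strategy in $G(c)$. Then he has a strategy in the bidding game, with bids in $[0,1]$ depending only on the states visited so far, such that (i) in every run the accepted bids have sum at most $1$, (ii) in every terminating run they have sum exactly $1$, and (iii) in every infinite run the bids tend to zero.
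\end{prop}
\begin{proof}
Let $\sigma$ be the winning strategy and let $\kappa$ denote the sum of the bids accepted so far. Once $\kappa=1$, player I always bids $0$. As long as $\kappa<1$, he keeps track of a position $p$, consistent with $\sigma$, such that $(p,\kappa)$ belongs to the current state. Initially $p=\emptyset$. If $(p,\kappa)$ is inactive he bids $0$, and the pair survives into the next state. If it is active he bids $\min\{1/c(p),1-\kappa\}$. If this is accepted, then either the sum reaches $1$ or the next state contains $(p,\kappa+1/c(p))$. If it is refused, he replaces $p$ by its unique successor in the next state in which he has played $\sigma(p)$.

Part (i) is clear, and (ii) holds because the state is non-empty while $\kappa<1$. For (iii), the accepted bids are summable. The non-zero refused bids are at most $1/c(p)$, where $p$ runs through the successive positions of a play consistent with $\sigma$. If there are infinitely many of them, then they tend to zero because $\sigma$ is winning.
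\end{proof}

\begin{prop}\label{prop:bidII}
Suppose that II has a winning strategy in $G(c)$, and let $\epsilon>0$. Then she has a strategy in the bidding game such that (i) in every run the absolute values of the accepted bids have sum at most $\epsilon$, and (ii) in no infinite run do the bids tend to zero.
\end{prop}
\begin{proof}
Let $\tau$ be the winning strategy. Player II always announces the reply given by $\tau$. At a state of level $j$, if she has previously accepted exactly $a$ bids at states of level $j$, then she accepts the bid $r$ iff $|r|\leq\epsilon\,2^{-j-a-1}$. Summing over $j\geq 1$ and $a\geq 0$ gives (i). For (ii), consider an infinite run.

We claim first that some level occurs infinitely often. Suppose not. The positions which appear in the states of the run form a finitely branching tree of positions consistent with $\tau$. The levels are unbounded, so this tree is infinite, and it has an infinite branch by K\"onig's Lemma. Each position on the branch is replaced by its successors at some step, and the level of that step is the color of the position. Distinct positions on the branch are replaced at distinct steps. So each color occurs only finitely often along the branch. Thus the branch is a win for I, which contradicts the choice of $\tau$.

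Let $j$ be the least level which occurs infinitely often. We claim next that only finitely many bids are accepted at level $j$. Discard an initial part of the run so that no level below $j$ occurs. From then on, a pair of color less than $j$ is never active, and so never changes. Consider two consecutive steps of level $j$. At the first there are no pairs of color greater than $j$. So every pair which is active at the second step descends, through the operations of Definition~\ref{defn:state}, from a pair which is active at the first. These operations never decrease $\kappa$. Hence the least value of $\kappa$ among the active pairs does not decrease from the first step to the second, and it increases by at least $1/j$ if the bid at the first step is accepted. Since it remains less than $1$, the claim follows.

So the threshold $\epsilon\,2^{-j-a-1}$ used at level $j$ is eventually constant, and infinitely many bids exceed it in absolute value.
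\end{proof}

\section{The Cubes and the Function Associated to a Coloring}\label{sec:cubes}

In this section we associate a function $f_c\in C(\R^n)$ to each coloring $c$. From here on the constants $C$ depend only on $n$. We first build a finitely branching tree of $n$-dimensional cubes, with root $[0,1]^n$, in which all the cubes of depth $m$ have side $\ell_m$. The sides are given by $\ell_0=1$ and
\begin{equation}\label{eqn:params}
\beta_m=2^{-m-2}, \hspace{6mm} b_m=\beta_m\ell_m, \hspace{6mm} P_m=4^{2^m}, \hspace{6mm} \ell_{m+1}=\frac{b_m}{4P_m}
\end{equation}
Each cube of the tree has a {\it stage} $h\geq 1$ and a {\it normal} $\nu\in\{1,2\}$. It is either a {\it bidding cube}, which carries a non-empty state and has normal $2$, or a {\it drift cube}, which carries an {\it amplitude} $\eta>0$.

Let $Q$ be a cube of the tree with depth $m$ and normal $\nu$. Let $Q^-$ be the concentric cube of side $\ell_m-2b_m$, and note that this side is a multiple of $b_m$. Divide $Q^-$ into {\it cells} of side $\ell_{m+1}$, indexed from the lowest corner by tuples $(z_1,\ldots,z_n)$ of natural numbers. The children of $Q$ are the following cells.
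\begin{enumerate}
\item[(i)] The {\it main children} are the cells with $z_\nu\equiv 0 \pmod 4$. They form complete layers orthogonal to $e_\nu$. For $0\leq a<P_m$, those with $z_\nu\equiv 4a\pmod{4P_m}$ make up the $a$-th {\it class}.
\item[(ii)] If $Q$ is a bidding cube, it also has {\it side children}. These are the cells with $z_i\equiv 2\pmod 4$ for every $i$.
\end{enumerate}
The concentric doubles of the side children lie in $Q^-$, and they are disjoint from each other and from the main children. For each main child of a bidding cube, fix a side child within distance $C\ell_{m+1}$, and call it the {\it companion} of the main child. Two cubes of the same depth have disjoint interiors.

The labels are assigned as follows. The root is a bidding cube of stage $1$ with state $S_0$. Let $Q$ be a bidding cube of depth $m$, stage $h$, and state $S$. The state will have at most $2^m$ elements, and so its replies can be listed, with repetitions if necessary, as $\theta_0,\ldots,\theta_{P_m-1}$. The main children in the $a$-th class are bidding cubes of stage $h$ with state $\rf(S,\theta_a)$. If $\acc(S)$ is non-empty, then the side children are bidding cubes of stage $h$ with state $\acc(S)$.

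If $\acc(S)$ is empty, then each side child begins a {\it drift phase}. Let $d=m+1$ be its depth. It and its descendants of depth less than $3d$ are drift cubes of stage $h$ and amplitude $1/(hd)$. Their normal is $2$ at the depths $d,d+2,\ldots,3d-2$, and $1$ at the depths $d+1,d+3,\ldots,3d-1$. Its descendants of depth $3d$ are bidding cubes of stage $h+1$ with state $S_0$.

Thus along a branch of the tree each stage consists of a run of the bidding game, in which passing to a side child is acceptance and passing to a main child is refusal. If the run terminates, then it is followed by a drift phase and by the next stage. In a drift phase of stage $h$, the amplitudes of the cubes with a given normal sum to $1/h$ along each branch. A drift cube of depth $m$ has amplitude at most $3/m$.

Let $K$ be the compact set of points which lie in cubes of every depth. Every cube of the tree meets $K$. Since children lie in the interior of their parent, each $x\in K$ lies in the cubes of exactly one branch, and it is interior to all of them.

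Next we attach a smooth vector field to each cube. Let $E_\nu$ be the matrix of the orthogonal projection onto the axis $e_\nu$, and let $E=E_1-E_2$. Fix a smooth function $\phi:\R\rightarrow\R$ of period $4$ with $\phi(t)=t$ on $[0,1]$. Suppose that $Q$ is a drift cube of depth $m$, normal $\nu$, and amplitude $\eta$. Choose a smooth $\chi_Q$ with values in $[0,1]$, compactly supported in the interior of $Q$, equal to $1$ on $Q^-$, and with $|\nabla\chi_Q|\leq C/b_m$. With $q$ the lowest corner of $Q^-$, put
\[
V_Q(x)=(-1)^{\nu+1}\,\eta\,\chi_Q(x)\,\ell_{m+1}\,\phi\Bigl(\frac{x_\nu-q_\nu}{\ell_{m+1}}\Bigr)\,e_\nu
\]
Since $\ell_{m+1}\leq b_m$, we have
\begin{equation}\label{eqn:V}
|V_Q|\leq C\eta\,\ell_{m+1}, \hspace{6mm} |DV_Q|\leq C\eta, \hspace{6mm} DV_Q=(-1)^{\nu+1}\eta E_\nu \mbox{ on each child of } Q
\end{equation}

For the bidding cubes, fix a smooth function $\zeta$, compactly supported in $(-1,1)^n$ and equal to $-x_1x_2$ on $[-\frac12,\frac12]^n$. Then $W=(\partial_2\zeta,-\partial_1\zeta,0,\ldots,0)$ is divergence-free, and $W(x)=-Ex$ on $[-\frac12,\frac12]^n$. If $Q$ is a bidding cube of depth $m$, put
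\[
W_Q(x)=\sum_{y}\ell_{m+1}\,W\Bigl(\frac{x-y}{\ell_{m+1}}\Bigr)
\]
where $y$ ranges over the centers of the side children. This field is divergence-free, is compactly supported in the interior of $Q$, vanishes on the main children, and satisfies
\begin{equation}\label{eqn:W}
|W_Q|\leq C\ell_{m+1}, \hspace{6mm} |DW_Q|\leq C, \hspace{6mm} DW_Q=-E \mbox{ on each side child of } Q
\end{equation}

We shall twice use the following remark on sums of such fields.

\begin{lem}\label{lem:sums}
For each cube $Q$ of the tree, let $U_Q$ be a smooth field which is compactly supported in the interior of $Q$ and affine on each child of $Q$. Let $U^m$ be the sum of the $U_Q$ over the cubes of depth less than $m$. Then (i) on a cube $Q$ of depth $m$, the derivative $DU^m$ is a constant matrix $M_Q$, namely the sum of the derivatives of the fields attached to the proper ancestors of $Q$. Further, (ii) if $Q$ has the greatest depth among the cubes of depth at most $m$ which contain $x$, then $DU^m(x)$ is either $M_Q$ or $M_Q+DU_Q(x)$.
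\end{lem}
\begin{proof}
The field $U_R$ vanishes near $x$ unless $x$ is interior to $R$. If $x\in Q$, then the only cubes of depth at most that of $Q$ which can have $x$ in their interior are $Q$ and its ancestors. Both parts follow.
\end{proof}

Let $f^m$ be the sum of the functions $\dv V_Q$ over the drift cubes of depth less than $m$. Apply the lemma with $U_Q=V_Q$ for drift cubes and $U_Q=0$ for bidding cubes. By (\ref{eqn:V}), on a cube $Q$ of depth $m$ the function $f^m$ has the constant value
\begin{equation}\label{eqn:fQ}
f_Q=\begin{cases}-\eta & \mbox{if $Q$ is a drift cube of normal $1$ and amplitude $\eta$}\\ 0 & \mbox{otherwise}\end{cases}
\end{equation}

\begin{prop}\label{prop:fc}
The functions $f^m$ converge uniformly to a continuous function $f_c$ which is supported in the unit cube and vanishes on $K$. The mean value of $f_c$ on a cube $Q$ of the tree is $f_Q$. The map $c\mapsto f_c$ is continuous, and indeed computable.
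\end{prop}
\begin{proof}
Let $m'\geq m\geq 1$. Off the cubes of depth $m$ we have $f^{m'}=f^m$. On these cubes we have $|f^{m'}|\leq C/m$, by Lemma~\ref{lem:sums}~(ii), (\ref{eqn:V}), (\ref{eqn:fQ}), and the bound on the amplitudes. So $|f^{m'}-f^m|\leq C/m$ everywhere, and the limit vanishes on $K$. If $Q$ has depth $m$, then on $Q$ the difference $f^{m'}-f^m$ is the divergence of a smooth field compactly supported in the interior of $Q$, and so it has mean zero. Finally, the listing of replies, the function $\phi$, and the cut-offs $\chi_Q$ can all be chosen computably, with computable derivatives. Then $f^m$ is computable, uniformly in $m$, from finitely many values of $c$, and it is within $C/m$ of $f_c$.
\end{proof}

\section{Matching Strategies with Primitives}\label{sec:calibrate}

We now show that $f_c$ is a divergence exactly when I wins $G(c)$, and then we deduce the main theorems. In one direction, the bids of player I tell us how much of each divergence-free field to add.

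\begin{thm}\label{thm:Iwins}
If I has a winning strategy in $G(c)$, then $f_c$ is the divergence of a Lipschitz, everywhere differentiable field supported in the unit cube.
\end{thm}
\begin{proof}
Let $Q$ be a bidding cube of stage $h$. Its state and the states of its ancestors of the same stage form a partial run of the bidding game. Let $r_Q\in[0,1]$ be the bid which the strategy of Proposition~\ref{prop:bidI} makes at this point. Put $\epsilon_Q=r_Q/h$ and $U_Q=\epsilon_QW_Q$. For a drift cube, let $\epsilon_Q$ be its amplitude and let $U_Q=V_Q$. In both cases, if $Q$ has depth $m$ and stage $h$, then
\[
\epsilon_Q\leq 1/h, \hspace{8mm} |U_Q|\leq C\ell_{m+1}, \hspace{8mm} |DU_Q|\leq C\epsilon_Q
\]
Let $U^m$ and $M_Q$ be as in Lemma~\ref{lem:sums}. The fields of a given depth have disjoint supports. So $U^m$ converges uniformly to a field $v$, and
\begin{equation}\label{eqn:vtail}
|v-U^m|\leq C\ell_{m+1}
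\end{equation}
Also $\dv U^m=f^m$. Near a point outside $K$ the sequence $U^m$ is eventually constant, and so $v$ is smooth there with divergence $f_c$.

Let us follow the matrices $M_Q$ along a branch. Suppose that $M_Q=0$ at the beginning of stage $h$, as is the case for $h=1$. During the run of the bidding game, (\ref{eqn:W}) gives $M_Q=-(\kappa/h)E$, where $\kappa$ is the sum of the bids accepted so far. If the run terminates, then $\kappa=1$. By (\ref{eqn:V}), the drift phase then adds $E_1/h$ and $-E_2/h$ in small installments, so that $M_Q=0$ again at the beginning of stage $h+1$. In particular $|M_Q|\leq C/h$ throughout stage $h$. By Lemma~\ref{lem:sums}~(ii) the derivatives $DU^m$ are uniformly bounded, and so $v$ is Lipschitz.

Now let $x\in K$, and let $Q_0\supseteq Q_1\supseteq\cdots$ be its branch. We claim that $\epsilon_{Q_m}\rightarrow 0$ and that $M_{Q_m}$ converges to a matrix $M$ of trace zero. If the branch passes through infinitely many stages, this follows from the bounds just given, with $M=0$. Otherwise the branch ends in an infinite run of the bidding game. Then the claim follows from Proposition~\ref{prop:bidI}~(i) and~(iii), with $M$ a multiple of $E$.

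Let $y\in Q_0$ be distinct from $x$, and let $m$ be greatest such that $y\in Q_m$. Since $x$ is interior to every cube of its branch, $m\rightarrow\infty$ as $y\rightarrow x$. We have $y\notin Q_{m+1}$ and $x\in Q_{m+1}^-$, so that $|y-x|\geq b_{m+1}=4P_{m+1}\ell_{m+2}$. On $Q_m$, the field $U^{m+1}$ is the sum of $U_{Q_m}$ and an affine field with matrix $M_{Q_m}$. Hence by (\ref{eqn:vtail}),
\[
|v(y)-v(x)-M_{Q_m}(y-x)|\leq C\epsilon_{Q_m}|y-x|+C\ell_{m+2}\leq C\Bigl(\epsilon_{Q_m}+\frac{1}{P_{m+1}}\Bigr)|y-x|
\]
So $v$ is differentiable at $x$ with $Dv(x)=M$, and $\dv v(x)=0=f_c(x)$.
\end{proof}

For any coloring, player I can secure parts (i) and (ii) of Proposition~\ref{prop:bidI} by bidding $1$ until a bid is accepted and $0$ afterwards. So the proof shows that {\it every} $f_c$ is the distributional divergence of a Lipschitz field. The obstruction which we are about to exhibit is therefore different from the known obstruction to Lipschitz solvability.

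For the converse we must deal with an arbitrary solution, which need not be of the above form. Let $v$ be a continuous field and let $R$ be a cube of side $\rho$. For $y\in R$, let $[y^-,y^+]$ be the segment through $y$ which crosses $R$ in the direction $e_i$, and put
\[
\delta_i^R(y)=v_i(y^+)-v_i(y^-), \hspace{8mm} A_i(R)=\frac{1}{\rho\,|R|}\int_R\delta_i^R
\]
For smooth $v$, the number $A_i(R)$ is the mean value of $\partial_iv_i$ on $R$. In general, $|R|\sum_iA_i(R)$ is the flux of $v$ out of $R$. The next lemma says that the layers of any one class inherit these mean values in the directions parallel to them.

\begin{lem}\label{lem:layers} (Layer Lemma)
Let $Q$ be a cube of the tree with depth $m$ and normal $\nu$. Suppose that $|v(y)-v(x)|\leq L|y-x|$ for all $x\in K\cap Q$ and $y\in Q$. Then for each $i\neq\nu$ and each class of main children of $Q$, the average of $A_i(R)$ over the cubes $R$ of the class differs from $A_i(Q)$ by at most $CL\beta_m$.
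\end{lem}
\begin{proof}
Every point of $Q$ is within $Cb_m$ of a child of $Q$, and hence of a point of $K\cap Q$. Therefore
\begin{equation}\label{eqn:coarse}
|v(y)-v(y')|\leq CL\,(|y-y'|+b_m) \hspace{8mm} (y,y'\in Q)
\end{equation}
Let $Z$ be the union of the class. Since $i\neq\nu$, the set $Z$ is a union of rows of cells which cross $Q^-$ in the direction $e_i$. The sum of the $A_i(R)$ along each row telescopes. So the average in question is the mean value of $\delta_i^{Q^-}$ on $Z$, divided by $(1-2\beta_m)\ell_m$.

We make three changes to this mean value, each at a cost of at most $CLb_m$. First, by (\ref{eqn:coarse}) we may replace $\delta_i^{Q^-}$ with $\delta_i^Q$. Second, we may replace $Z$ with $Q^-$. For, if $Q^-$ is divided into cubes of side $b_m$, then $Z$ occupies the same fraction of each, and by (\ref{eqn:coarse}) the oscillation of $\delta_i^Q$ on each is at most $CLb_m$. Third, we may replace $Q^-$ with $Q$, because $|\delta_i^Q|\leq CL\ell_m$ and $Q\setminus Q^-$ has volume at most $C\beta_m|Q|$. So the average is within $CL\beta_m$ of $A_i(Q)/(1-2\beta_m)$. Since $|A_i(Q)|\leq CL$ and $\beta_m\leq\frac14$, the lemma follows.
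\end{proof}

\begin{thm}\label{thm:IIwins}
If II has a winning strategy in $G(c)$, then $f_c\notin\Div_n$.
\end{thm}
\begin{proof}
Suppose that $v$ is everywhere differentiable and $\dv v=f_c$. The sets
\[
K_L=\{x\in K:|v(y)-v(x)|\leq L|y-x| \mbox{ for all } y\in[0,1]^n\} \hspace{8mm} (L=1,2,\ldots)
\]
are closed and cover $K$. By the Baire Category Theorem there are an $L$ and a cube $Q_\ast$ of the tree with $K\cap Q_\ast\subseteq K_L$. Since repeated acceptance empties any state, every cube has a descendant which begins a stage. So we may assume that $Q_\ast$ begins a stage. The Layer Lemma applies to $Q_\ast$ and to all of its descendants.

Let $Q$ be one of these cubes, and let $m$ be its depth. If $Q$ has normal $2$, then by the Layer Lemma with $i=1$, every class of its main children contains a cube $R$ with
\begin{equation}\label{eqn:keep}
A_1(R)\geq A_1(Q)-CL\beta_m
\end{equation}
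Suppose instead that $Q$ has normal $1$, so that it is a drift cube of some amplitude $\eta$. By Lemma~\ref{lem:standard}~(iv), Proposition~\ref{prop:fc} and (\ref{eqn:fQ}), for each child $R$ of $Q$ we have
\[
A_1(Q)=-\eta-\sum_{i\neq 1}A_i(Q), \hspace{10mm} A_1(R)=-\sum_{i\neq 1}A_i(R)
\]
Applying the Layer Lemma to each $i\neq 1$ and adding, we find a child $R$ with
\begin{equation}\label{eqn:gain}
A_1(R)\geq A_1(Q)+\eta-CL\beta_m
\end{equation}

We now choose a branch $(Q_m)$ through $Q_\ast$. From a drift cube, pass to a child which satisfies (\ref{eqn:keep}) or (\ref{eqn:gain}), according to the normal. On the bidding cubes of stage $h$, follow the strategy for II given by Proposition~\ref{prop:bidII} with $\epsilon=2^{-h}$, in the following way. At the bidding cube $Q$, the strategy announces a reply. Choose a class of main children corresponding to this reply, and in it a cube $R$ satisfying (\ref{eqn:keep}). Let $R'$ be the companion of $R$, and take the bid of player I to be
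\[
r=A_1(R')-A_1(R)
\]
If the strategy accepts, pass to $R'$, and if it refuses, pass to $R$. In either case the label of the new cube matches the next state of the run.

Let $x$ be the point common to the cubes of this branch. Since $v$ is differentiable at $x$, we have $A_1(R_m)\rightarrow\partial_1v_1(x)$ for any cubes $R_m$ of side $\ell_m$ which lie within $C\ell_m$ of $x$. This applies to the cubes $Q_m$. It also applies to both of the cubes $R,R'$ considered at each bidding step, since one of them contains $x$ and the other is nearby. So the bids tend to zero. By Proposition~\ref{prop:bidII}~(ii), each run of the bidding game along the branch terminates, and the branch passes through every later stage.

Now add up the changes in $A_1(Q_m)$. The error terms in (\ref{eqn:keep}) and (\ref{eqn:gain}) have sum at most $CL\sum_m\beta_m<\infty$ over the whole branch. Apart from these, in stage $h$ the accepted bids cause a loss of at most $2^{-h}$, while the drift phase causes a gain of at least $1/h$. Since $\sum_h(1/h-2^{-h})=\infty$, the sequence $A_1(Q_m)$ is unbounded. But it converges to $\partial_1v_1(x)$, and this is a contradiction.
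\end{proof}

Since $G(c)$ is determined, the last two theorems show that
\begin{equation}\label{eqn:equiv}
f_c\in\Div_n \;\Longleftrightarrow\; \mbox{I has a winning strategy in } G(c)
\end{equation}
We can now prove the theorems stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Identify functions with $n$-forms and vector fields with $(n-1)$-forms. Then $\Div_n$ is $\Delta_{n,n}$, which is in $\GP$ by Corollary~\ref{cor:upper}. By Lemma~\ref{lem:normal}, Proposition~\ref{prop:fc} and (\ref{eqn:equiv}), every $\GP$ subset of $\omega^\omega$ is the preimage of $\Div_n$ under a continuous map $z\mapsto f_{c_z}$. So $\Div_n$ is complete. It is $\mathbf{\Delta}^1_2$ because, by determinacy, both it and its complement are defined by the existence of a winning strategy in a Borel game. Finally, the analytic sets, the coanalytic sets, and the $R$-sets are each closed under continuous preimages, and in $\omega^\omega$ they are all $\GS$ (cf.\ \cite{Bur83}). Since some $\GP$ subset of $\omega^\omega$ is not $\GS$, the set $\Div_n$ belongs to none of these classes.
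\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:effective}]
We use two facts about the lightface class $\Gamma=\Game\Sigma^0_3$. First, it is a Spector pointclass which contains $\Pi^1_1$ (cf.\ \cite{Mos09} \S6D). Second, by the theorem on restricted quantification for Spector pointclasses (\cite{Mos09} 4D.3), if $P\subseteq\omega\times 2^\omega$ is in $\Gamma$, then so is $\{e:\exists\,X\in\mathcal{D}\;P(e,X)\}$.

Since $\Gamma$ has a universal set, there is an $A\subseteq\omega$ which is $\Game\Pi^0_3$ but not in $\Gamma$. By Lemma~\ref{lem:normal}, Proposition~\ref{prop:fc} and (\ref{eqn:equiv}), there are uniformly computable functions $f_{c_e}$ such that $e\in A$ iff $f_{c_e}\in\Div_n$. Let $P(e,X)$ say that $X$ is the code of a continuous field which at every point is differentiable with divergence $f_{c_e}$. This relation is $\Pi^1_1$, and hence in $\Gamma$. So $A'=\{e:\exists\,X\in\mathcal{D}\;P(e,X)\}$ is a subset of $A$ which is in $\Gamma$, and there must be some $e\in A\setminus A'$. Then $f=f_{c_e}$ satisfies (ii), and it satisfies (i) by Theorem~\ref{thm:Iwins}.
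\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forms}]
Both sets are in $\GP$ by Corollary~\ref{cor:upper}. For $f\in C(\R^k)$, consider the form $\tilde f=f(x_1,\ldots,x_k)\,dx_1\wedge\cdots\wedge dx_k$ on $\R^n$. A primitive of $f$ pulls back, under the projection $\R^n\rightarrow\R^k$, to a primitive of $\tilde f$. A primitive of $\tilde f$ pulls back, under the inclusion $\R^k\rightarrow\R^n$, to a primitive of $f$. So $f\mapsto\tilde f$ is a continuous reduction of $\Div_k$ to $\Delta_{n,k}$, and $f\mapsto(\tilde f,\tilde f,\ldots)$ is a continuous reduction of $\Div_k$ to $\overline{\Delta}_{n,k}$. Since $k\geq 2$, the result follows from Theorem~\ref{thm:main}.
\end{proof}

\section{Further Questions}\label{sec:questions}

The results above suggest several problems which we have not been able to settle.

\begin{Q}
The divergence equation is the linearization of the prescribed Jacobian equation studied in \cite{BK98} and \cite{McM98}. What is the complexity of the set of positive continuous functions which are Jacobians of everywhere differentiable homeomorphisms of $\R^n$? The averaging in Proposition~\ref{prop:average} depends on linearity, and so it is not even clear that this set is $\mathbf{\Delta}^1_2$.
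\end{Q}

\begin{Q}
For a first-order system $\mathcal{A}$ with constant coefficients, consider the set of continuous $f$ for which $\mathcal{A}v=f$ has an everywhere differentiable solution. Can its complexity be read off from the symbol of $\mathcal{A}$? Is it ever $\mathbf{\Sigma}^1_2$-complete?
\end{Q}

\begin{Q}
Dougherty and Kechris \cite{DK91} characterized the hyperarithmetic reals as the integrals of derivatives with computable codes. Is there an analogous characterization of the class $\mathcal{D}$? In particular, for each $X\in\mathcal{D}$, is there a computable $f\in\Div_2$ all of whose primitives compute $X$?
\end{Q}

\end{document}
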